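\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\K}{\mathcal{K}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Divergence-free natural tensors and variational principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a divergence-free symmetric tensor built naturally from a metric need not come from a Lagrangian. This answers Takens' problem for metric field theories in the negative, in every dimension $n\ge2$. We also find where the failure begins: tensors with at most $n+1$ covariant derivatives in each term are always variational, and for $n+2$ derivatives the obstructions are the closed basic $(n+2)$-forms on the space of curvature tensors. In dimension four, the least order of a counterexample is five.
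\end{abstract}

\maketitle

\section*{Introduction}

Recall that, by the second theorem of Noether, the Euler--Lagrange tensor $T^{ab}$ of a generally covariant Lagrangian of a metric satisfies
\[
\nabla_aT^{ab}=0
\]
for all metrics; for the Einstein tensor, this is the contracted Bianchi identity. This property is what makes $T$ eligible as the left hand side of a gravitational field equation, and one would like to know whether it has any other source. Is every divergence-free symmetric tensor built naturally from a metric and its derivatives an Euler--Lagrange tensor? This question, known as Takens' problem for metric field theories, is the subject of the present paper.

Our first goal is to show that the answer is negative in every dimension $n\ge2$ (Theorem~\ref{th:gram}). The counterexamples are explicit polynomials in the curvature and its covariant derivatives, and they do not admit even a local, non-covariant Lagrangian. For $n\ge4$ they can be chosen of order five in the metric. Our second goal is to determine how far the expected statement does hold. The relevant measure is the \emph{weight} of a tensor, the largest total number of covariant derivatives in one of its terms; the dependence on the undifferentiated curvature may be arbitrary. We prove that divergence-free tensors of weight at most $n+1$ are variational (Theorem~\ref{th:small}), and we classify the counterexamples of weight $n+2$, which exist on oriented manifolds for all $n\ge4$ (Theorem~\ref{th:critical}). It follows that a formula which is divergence-free in all dimensions is always variational. It also follows that in dimension four the answer is positive up to order four and negative from order five on. In dimensions $n\ge5$, the single order that we leave undecided is four.

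The question goes back to the 1970s. Divergence-free tensors of order two were classified by Lovelock \cite{Lovelock}, and Takens \cite{Takens} treated them as an instance of his general problem on the converse of Noether's theorems. Anderson and Pohjanpelto studied that problem for polynomial equations \cite{AP95} and for vector fields \cite{AP96}, where they found both positive results and counterexamples. For metrics, the strongest result known to us is their theorem that the answer is positive in order three \cite{AP12}; we recover it in Section~\ref{sec:four}. The case of arbitrary order was surveyed as an unsolved problem by Deser and Pang \cite{DP}. The separate question of when a variational natural tensor has a natural Lagrangian was settled by Anderson \cite{Anderson}.

Our method resembles a step in the computation of the twisted pre-Lie operad by Dotsenko and Khoroshkin \cite[Th.~5.1]{DK}, who build on \cite{LV,Willwacher}. They filter a complex of trees by the number of edges, so that only one term of the differential survives. That term takes the label off a distinguished vertex and puts it on a new univalent neighbour, and it is injective. We filter the obstruction to variationality by weight, and find that the leading term of the conservation law is the same operation on graphs of curvature tensors. In a fixed dimension this operation has a kernel, and the counterexamples come from that kernel. In the setting of polynomial equations, the linear independence argument that gives injectivity for small graphs is due to Anderson and Pohjanpelto \cite{AP95}.

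Throughout the paper, manifolds are oriented and have dimension $n\ge2$, and metrics have an arbitrary fixed signature. A natural tensor depends smoothly on a finite jet of the metric and commutes with orientation preserving local diffeomorphisms. By a \emph{divergence-free tensor} we mean a natural symmetric $2$-tensor whose divergence vanishes for all metrics. We call it \emph{variational} if it is locally the Euler--Lagrange tensor of some Lagrangian. Variations that appear under an integral sign have compact support. Our reference for the formal calculus of variations is \cite{Olver}.

\section{Combinatorics related to natural tensors}\label{sec:comb}

Let $V$ be an oriented $n$-dimensional real vector space with a constant metric $\eta$, let $G=SO(\eta)$, and let $\K$ be the space of algebraic curvature tensors. For a symmetric $2$-tensor field $u$ on $V$, we denote by $\rho(u)\colon V\to\K$ the derivative at $t=0$ of the curvature of $\eta+tu$. By the theorem of Saint-Venant, a polynomial field $u$ satisfies $\rho(u)=0$ if and only if $u=L_\xi\eta$ for a polynomial vector field $\xi$. Let $\K_k\subset S^kV^*\otimes\K$ be the space of all values of $\partial^k\rho(u)$ at the origin, so that $\K_0=\K$.

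We write a metric in normal coordinates as $\eta+g_2+g_3+\cdots$, with $g_j$ homogeneous of degree $j$, and put $y_k=\partial^k\rho(g_{k+2})$. It is classical, see \cite{Epstein}, that the variables $y_0,\dots,y_{r-2}$ identify the $r$-jets of metrics in normal coordinates with $\K_0\oplus\dots\oplus\K_{r-2}$. Natural tensors of order at most $r$ are the smooth $G$-equivariant functions of these variables.

We give $y_k$ the weight $k$. A natural tensor has \emph{weight at most $\nu$} if it is a polynomial in $y_1,y_2,\dots$, with coefficients smooth in $y_0=R$, all of whose monomials have weight at most $\nu$. A nonlinear term of $\nabla^kR$ at the origin distributes $k+2$ derivatives among at least two factors $g_j$. Therefore
\begin{equation}\label{eq:nabla}
\nabla^kR=y_k+(\text{weight}\le k-2),\qquad \nabla y_k=y_{k+1}+(\text{weight}\le k-1).
\end{equation}

We shall test all identities on \emph{waves}, by which we mean constant multiples of the fields $e^2\exp\langle p,x\rangle$ with $p,e\in V^*$. For a wave $v$ we have $\rho(v)=R\exp\langle p,x\rangle$, where $R$ is a multiple of $(p\wedge e)^2$. Let us say that $R\in\K$ is \emph{carried} by a plane $\Pi\subset V^*$ if $R\in(\Lambda^2\Pi)^{\otimes2}$. Every such $R$, together with any nonzero $p\in\Pi$, comes from a wave. Since the jets of waves span all jets, the vectors
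\begin{equation}\label{eq:wave}
w=(R,\ p\otimes R,\ p^2\otimes R,\ \dots),\qquad p\in\Pi,\quad R\text{ carried by }\Pi,
\end{equation}
span each of the spaces $\K_0\oplus\dots\oplus\K_k$.

A polynomial natural tensor is a linear combination of graphs, whose vertices carry the variables $y_k$ and whose edges are contractions of indices, compare \cite{Markl}. A one-form in the variables $y_k$ is then a combination of graphs with one marked vertex. Contracting it with the total derivative $y_k\mapsto y_{k+1}$ erases the mark and joins the formerly marked vertex to a new univalent one. We call this operation \emph{grafting}. After polarisation, the $m$ vertices of a graph carry $m$ waves, a one-form becomes a collection $(B_1,\dots,B_m)$ indexed by the position of the mark, and grafting becomes the map
\[
(B_1,\dots,B_m)\longmapsto\sum_jp_j\otimes B_j .
\]
For $m\le n$ the covectors $p_j$ are generically independent, so the new edge remembers the marked vertex and grafting is injective, as it is in \cite{DK}. The rest of this section deals with arbitrary $m$; here we work over $\C$.

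Let us call planes $\Pi_1,\dots,\Pi_m\subset V^*_\C$ \emph{admissible} if there are $\xi_l\in\Pi_l$ such that any $n$ or fewer of them are linearly independent. This is an open dense condition. Let $A$ be the algebra of polynomial functions of $(p_1,\dots,p_m)\in E=\bigoplus_l\Pi_l$, and let $\p\subset A$ be the ideal generated by the components of
\[
P=p_1+\dots+p_m .
\]
We write $p_l=c_l\xi_l+d_l\zeta_l$ in a basis of $\Pi_l$. The support of a monomial is the set of those $l$ for which it involves $c_l$ or $d_l$. For $S\subset\{1,\dots,m\}$, we denote by $I_S$ the ideal spanned by the monomials whose support, together with $S$, has more than $n$ elements.

\begin{theorem}\label{th:tor}
Suppose that the planes are admissible and $m\ge n$. For all $S$ and all $r\ge1$, the product map $\p^r\otimes_AI_S\to\p^r\cap I_S$ is an isomorphism.
\end{theorem}

\begin{proof}
We filter the Koszul complex of $P$ with coefficients in $A/I_S$ by the degree in the variables $d_l$. This filtration is finite in each total degree. The associated graded complex is the Koszul complex of $P'=\sum_lc_l\xi_l$, and it splits as a sum over the monomials in the $d_l$.

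Fix such a monomial, and let $S'$ be the union of its support with $S$. The corresponding summand of $A/I_S$ is zero if $|S'|>n$. Otherwise it is the Stanley--Reisner ring, in the variables $c_l$, of the simplicial complex
\[
\{F\subset\{1,\dots,m\}\ :\ |F\cup S'|\le n\}.
\]
This is the join of a simplex with a skeleton of a simplex, and its facets have $n$ vertices. It is shellable, so its ring is Cohen--Macaulay of dimension $n$. By admissibility, the $n$ components of $P'$ restrict to independent linear forms on each facet. They therefore form a system of parameters, and hence a regular sequence; see \cite[Ch.~III, \S2]{Stanley} for both facts.

Thus the Koszul complex of $P$ on $A/I_S$ has no higher homology. The components of $P$ are independent linear forms on $E$, so this means that $\Tor^A_i(A/\p,A/I_S)=0$ for $i>0$. As the quotients $\p^r/\p^{r+1}$ are free over $A/\p$, we have $\Tor^A_i(A/\p^r,A/I_S)=0$ for $i>0$ as well. For $i=1$ and $i=2$, these groups are the cokernel and the kernel of the product map.
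\end{proof}

For an $n$-element set $L$, we write $\det(p_L)$ for the determinant of the $p_l$, $l\in L$, taken in increasing order. For $j\in J$, we let $\epsilon(j,J)=(-1)^{i-1}$ if $j$ is the $i$-th element of~$J$.

\begin{theorem}\label{th:graft}
Suppose that the planes are admissible. Let $B_1,\dots,B_m\colon E\to S^2V_\C$ be homogeneous polynomial maps of degree $\nu$ such that
\begin{equation}\label{eq:B}
\sum_jp_j\otimes B_j=0,\qquad B_j(P,-)=0\quad(1\le j\le m).
\end{equation}
\begin{enumerate}
\item If $m\le n$ or $\nu\le n+1$, then all $B_j$ vanish.
\item If $\nu=n+2$, there are unique quadratic maps $\omega_J\colon V^*_\C\to S^2V_\C$, indexed by the $(n+1)$-element subsets $J$ of $\{1,\dots,m\}$, such that
\[
B_j=\sum_{J\ni j}\epsilon(j,J)\det(p_{J\setminus j})\,\omega_J(P).
\]
They satisfy $\omega_J(q)(q,-)=0$ for all $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $j\in J$ and $|J|\le n$, the covectors $p_l$, $l\in J$, are independent at a generic point of $\bigoplus_{l\in J}\Pi_l$. By the first equation, $B_j$ vanishes on that subspace. Hence the components of $B_j$ lie in $I_{\{j\}}$, and in particular they vanish for $m\le n$.

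Let $m>n$. We include the components of $P$ in a system of linear coordinates on $E$ and expand $B_j$ in powers of $P$. The second equation kills the constant term. It also says that the coefficient $C^{abc}$ of the linear term $C^{abc}P_c$ is skew in $a,c$; being symmetric in $a,b$, this coefficient vanishes. So the components of $B_j$ lie in $\p^2\cap I_{\{j\}}$, which equals $\p^2I_{\{j\}}$ by Theorem~\ref{th:tor}. The ideal $I_{\{j\}}$ starts in degree $n$, which proves~(1).

For $\nu=n+2$, Theorem~\ref{th:tor} gives a unique expression
\[
B_j=\sum_{|L|=n,\ j\notin L}b_{j,L}(P;p_L),
\]
where $b_{j,L}(q;p_L)$ is quadratic in $q$ and multilinear in the $p_l$, $l\in L$. We substitute this in the first equation. Since the product map is injective on $\p^2\otimes_AI_\varnothing$, we obtain
\[
\sum_{j\in J}p_j\otimes b_{j,J\setminus j}(q;p_{J\setminus j})=0
\]
for each $J$ with $|J|=n+1$ and for an independent variable $q$. By Cramer's rule, the ratio $\epsilon(j,J)\,b_{j,J\setminus j}/\det(p_{J\setminus j})$ is the same for all $j\in J$. Its $j$-th expression does not involve $p_j$, so it is a function $\omega_J$ of $q$ alone. The last assertion follows from the second equation and the injectivity of the product map on $\p^3\otimes_AI_{\{j\}}$.
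\end{proof}

\section{The Helmholtz operator and its leading part}\label{sec:helm}

A natural symmetric $2$-tensor $T$ defines a one-form on the space of metrics,
\[
\theta_g(h)=\int T^{ab}h_{ab}\vol_g .
\]
Its exterior derivative $\delta\theta$ has the form
\[
\delta\theta_g(h,k)=D_h\theta(k)-D_k\theta(h)=\int H_g(h)^{ab}k_{ab}\vol_g ,
\]
where $D$ denotes linearisation in $g$. Here $H$ is a natural skew-adjoint differential operator, the \emph{Helmholtz operator} of $T$. The tensor $T$ is variational if and only if $H=0$, see \cite[Th.~5.92]{Olver}. Let us record the standard first step in Takens' problem.

\begin{theorem}[{\cite{Takens,AP12}}]\label{th:takens}
If $T$ is divergence-free, then $H_g(L_\xi g)=0$ for every vector field~$\xi$.
\end{theorem}

\begin{proof}
We may assume that $\xi$ has compact support. Put $\mathbf T=T\vol_g$. Differentiating the identity $\int\mathbf T\cdot L_\xi g=0$ in the direction $k$, we get
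\[
\int D_k\mathbf T\cdot L_\xi g=-\int\mathbf T\cdot L_\xi k=\int L_\xi\mathbf T\cdot k .
\]
By naturality, $L_\xi\mathbf T=D_{L_\xi g}\mathbf T$, so $\delta\theta(L_\xi g,k)=0$.
\end{proof}

We extend the weight filtration to operators by giving $\nabla^sh$ the weight $s-2$. Thus, if $H(h)=\sum_sH_s\cdot\nabla^{(s)}h$ in terms of symmetrised covariant derivatives, $H$ has weight at most $\nu$ when each $H_s$ has weight at most $\nu+2-s$. The variation of $y_k$ has weight at most $k$, and neither integration by parts nor commutation of covariant derivatives raises the weight. Consequently, if $T$ has weight at most $\nu$, so does $H$.

Suppose that $H$ has weight at most $\nu$, and let $\bar H_s$ be the part of $H_s$ of weight exactly $\nu+2-s$. The \emph{leading part} of $H$ in weight $\nu$ is the following operator on the flat space $V$, which depends on a symmetric tensor field $u$:
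\[
\bar H_u(h)=\sum_s\bar H_s\bigl(\rho(u),\partial\rho(u),\partial^2\rho(u),\dots\bigr)\cdot\partial^sh .
\]
It vanishes if and only if $H$ has weight at most $\nu-1$. The leading part $\bar T_u$ of a tensor of weight at most $\nu$ is defined in the same way.

\begin{theorem}\label{th:lead}
Let $T$ be divergence-free, and let $H$ have weight at most $\nu$.
\begin{enumerate}
\item The expression $\int\bar H_u(h)\cdot k\,dx$ is a closed two-form on the space of fields $u$.
\item We have $\bar H_u(L_\xi\eta)=0$ for all vector fields $\xi$.
\item We have $\bar H_u(L_\xi u)=0$ for all Killing fields $\xi$ of $\eta$.
\item If $T$ also has weight at most $\nu$, then $\bar H$ is the Helmholtz operator of $\bar T$.
\end{enumerate}
\end{theorem}

\begin{proof}
On a bounded region of $V$ and for small $\varepsilon>0$, consider the metric
\[
g_\varepsilon=\varepsilon^2(\eta+\varepsilon^2u),
\]
and take components in the frame obtained by orthonormalising a constant $\eta$-orthonormal frame. The variation $h$ of $u$ corresponds to the variation $\varepsilon^4h$ of $g_\varepsilon$. We have
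\[
y_k=\varepsilon^{-k}\bigl(\partial^k\rho(u)+O(\varepsilon^2)\bigr),\qquad
\nabla^{(s)}(\varepsilon^4h)=\varepsilon^{2-s}\bigl(\partial^sh+O(\varepsilon^2)\bigr).
\]
Hence $\varepsilon^\nu H_{g_\varepsilon}(\varepsilon^4h)$ is a smooth function of $\varepsilon$ and of the jets of $u$ and $h$, up to and including $\varepsilon=0$, where it equals $\bar H_u(h)$.

It follows that the pullback of $\varepsilon^{\nu-n-2}\delta\theta$ under $u\mapsto g_\varepsilon$ converges, with its derivatives in $u$, to the expression in~(1). That expression is therefore skew and closed. Under the assumption of~(4), the pullback of $\varepsilon^{\nu-n-2}\theta$ converges in the same sense to the one-form of $\bar T$, which proves~(4). Finally, $L_\xi g_\varepsilon=\varepsilon^2L_\xi\eta+\varepsilon^4L_\xi u$, so (2) and~(3) are limits of Theorem~\ref{th:takens}.
\end{proof}

By~(2) and the theorem of Saint-Venant, $\bar H_u(h)$ depends on $h$ only through the derivatives $\partial^k\rho(h)$, $k\ge0$. We may thus view $\bar H$ as an $S^2V$-valued one-form in the variables $y_k$, homogeneous of weight $\nu$. Fix $R_*\in\K$ and $m\ge1$ vectors $w_l$ as in \eqref{eq:wave}, with data $\Pi_l$, $R_l$, $p_l$. The \emph{$m$-wave component} of $\bar H$ at $R_*$ is the collection
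\[
B_j=\Bigl(\prod_{l\ne j}\partial_{w_l}\Bigr)\bar H(w_j)\Big|_{y=(R_*,0,0,\dots)},\qquad 1\le j\le m .
\]
Each $B_j$ is multilinear in $R_1,\dots,R_m$ and is a homogeneous polynomial of degree $\nu$ in $p_1,\dots,p_m$. In particular, it makes sense for complex planes.

\begin{corollary}\label{cor:comp}
The wave components of $\bar H$ satisfy \eqref{eq:B}. If they vanish for all $R_*$, all $m$ and all admissible planes, then $\bar H=0$.
\end{corollary}

\begin{proof}
Choose a quadratic field $u_*$ with $\rho(u_*)=R_*$, and let $u=u_*+\sum_lt_lv_l$, where $v_l$ is a wave with data $p_l$, $R_l$. Then $B_j\exp\langle P,x\rangle$ is the Taylor coefficient of $\prod_{l\ne j}t_l$ in $\bar H_u(v_j)$. We apply Theorem~\ref{th:lead}(3) to a translation $\partial_a$ and note that $\rho(\partial_au_*)=0$; the coefficient of $t_1\cdots t_m$ is the first equation of \eqref{eq:B}. By~(1) and~(2) of the same theorem, $\partial_a\bar H_u(h)^{ab}=0$, which gives the second equation. Both are polynomial identities, so they extend to all complex data.

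If all components vanish, the Taylor series of $\bar H$ vanishes at every point $(R_*,0,0,\dots)$. Since $\bar H$ is polynomial in $y_1,y_2,\dots$, it is zero.
\end{proof}

\section{Tensors that are not variational}\label{sec:examples}

Theorem~\ref{th:graft} suggests that counterexamples should involve determinants. We produce them by transgression. Suppose that to each metric, or to each field $u$, a differential operator assigns a map $\Phi$ from the manifold to a vector space $W$. For an $(n+q)$-form $\alpha$ on $W$ with $q\ge1$, put
\[
\tau(\alpha)(h_1,\dots,h_q)=\int\alpha_\Phi(D_{h_1}\Phi,\dots,D_{h_q}\Phi,\partial_1\Phi,\dots,\partial_n\Phi)\,dx^1\cdots dx^n .
\]
This is the integral along the manifold of the pullback of $\alpha$, so the Stokes formula gives
\begin{equation}\label{eq:stokes}
\delta\tau(\alpha)=\tau(d\alpha).
\end{equation}

We shall use the classical fact that, for $n\ge3$, the number of algebraically independent $O(\eta)$-invariant polynomials on $\K$ is $n^2(n^2-1)/12-n(n-1)/2$. For $n\ge4$, this number is at least $n+2$.

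\subsection{Gram determinants}

Let $f_0,\dots,f_n$ be polynomial scalar invariants of the metric that do not involve the orientation. We define a symmetric tensor $T$ by integrating by parts in
\begin{equation}\label{eq:gram}
\int T^{ab}h_{ab}\vol_g=\int\det
\begin{pmatrix}
D_hf_0&\langle df_0,df_1\rangle&\cdots&\langle df_0,df_n\rangle\\
\vdots&\vdots&&\vdots\\
D_hf_n&\langle df_n,df_1\rangle&\cdots&\langle df_n,df_n\rangle
\end{pmatrix}\vol_g .
\end{equation}
It is polynomial in the curvature and its covariant derivatives, and it is natural for all local diffeomorphisms, including those that reverse the orientation.

\begin{theorem}\label{th:gram}
In dimension $n$, the tensor \eqref{eq:gram} is divergence-free. It is not variational in either of the following cases:
\begin{enumerate}
\item $n\ge2$, $f_0=\Delta^n\mathrm{Scal}$ and $f_i=\Delta^{i-1}\mathrm{Scal}$ for $1\le i\le n$, where $\mathrm{Scal}$ is the scalar curvature and $\Delta=\nabla^a\nabla_a$;
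\item $n\ge4$, and $f_0,\dots,f_n$ are algebraically independent invariant polynomials on $\K$. In this case $T$ has order at most five.
\end{enumerate}
\end{theorem}

\begin{proof}
For $h=L_\xi g$ we have $D_hf_i=df_i(\xi)$, so the $i$-th row of the matrix is a fixed linear function of $df_i$. The $n+1$ covectors $df_i$ are linearly dependent, hence $\theta(L_\xi g)=0$ for all $\xi$. This means that $T$ is divergence-free.

Define the function $J$ by $df_1\wedge\dots\wedge df_n=J\vol_g$, and let $\Phi=(J,f_0,\dots,f_n)$, with values in the space with coordinates $z,z_0,\dots,z_n$. Expanding the determinant along its first column, we see that $\theta=\pm\tau(z\,dz_0\wedge\dots\wedge dz_n)$. By \eqref{eq:stokes},
\[
\delta\theta=\pm\tau(dz\wedge dz_0\wedge\dots\wedge dz_n).
\]
On the open set where $J\ne0$, we write $df_0=\sum_{i=1}^na_i\,df_i$ and $dJ=\sum_{i=1}^nb_i\,df_i$, and introduce the scalar-valued operators
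\[
\mathcal P(h)=D_hf_0-\sum_{i=1}^na_iD_hf_i,\qquad \mathcal Q(h)=D_hJ-\sum_{i=1}^nb_iD_hf_i .
\]
Modulo the vectors $\partial_a\Phi$, the vector $D_h\Phi$ equals $(\mathcal Q(h),\mathcal P(h),0,\dots,0)$. Therefore, on that open set,
\[
H=\pm(\mathcal P^*J\mathcal Q-\mathcal Q^*J\mathcal P).
\]
Suppose that $\mathcal P$ has even order, that $\mathcal Q$ has odd order, and that their principal symbols $\sigma_{\mathcal P}$, $\sigma_{\mathcal Q}$ are nonzero polynomials at some point where $J\ne0$. Then $H$ has the symbol
\[
\pm J(\sigma_{\mathcal P}\otimes\sigma_{\mathcal Q}+\sigma_{\mathcal Q}\otimes\sigma_{\mathcal P})\ne0,
\]
and $T$ is not variational. It remains to find such a point in both cases.

In case~(1), take $g=(1+t\phi)\eta$ with $\phi=\sum_{i=1}^nx_i\,\eta(x,x)^i$, where $x_1,\dots,x_n$ are linear coordinates. Then $f_i=-t(n-1)\Delta^i\phi+O(t^2)$ for $1\le i\le n$, and the differential of $\Delta^i\phi$ at the origin is a nonzero multiple of $dx_i$. So $J\ne0$ at the origin for small $t\ne0$. The linearisation of $\Delta^k\mathrm{Scal}$ has order $2k+2$ and the nonzero symbol
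\[
h\longmapsto\langle p,p\rangle^k\bigl(h(p,p)-\langle p,p\rangle\tr h\bigr).
\]
Hence $\mathcal P$ has order $2n+2$. The operator $\mathcal Q$ has order $2n+1$, since its symbol is that of $Df_n$ multiplied by $df_1\wedge\dots\wedge df_{n-1}\wedge p/\vol_g$.

In case~(2), choose $y_0\in\K$ at which the differentials $\lambda_0,\dots,\lambda_n\in\K^*$ of the $f_i$ are independent. For $n$ generic waves, both $\det(\lambda_i(R_l))_{1\le i,l\le n}$ and $\det(p_1,\dots,p_n)$ are nonzero. Their product is the value of $J$ at $y_1=\sum_lp_l\otimes R_l$. At this jet, the second order part of $\mathcal P$ is given by the nonzero functional $\lambda_0-\sum_ia_i\lambda_i$ on $\K$. The third order part of $\mathcal Q$ is given by the functional $\partial J/\partial y_1$ on $\K_1$, which is nonzero because $J$ is homogeneous of degree $n$ in $y_1$ and $J\ne0$. Finally, $T$ is obtained by applying the second order operators $(Df_i)^*$ to scalars of order three, so it has order at most five.
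\end{proof}

\subsection{Basic forms}

To lower the weight, we transgress forms on $\K$ itself. Let $\bar\tau$ denote the transgression for $\Phi=\rho(u)$. We begin with an observation that will be used several times:
\begin{equation}\label{eq:test}
\parbox{0.85\textwidth}{a multilinear function of $N\ge n+1$ arguments in $\K$ is zero if it vanishes on the tensors $R_1,\dots,R_N$ of all waves such that $\sum_lp_l=0$ and any $n$ of the $p_l$ are independent.}
\end{equation}
Indeed, generic planes contain covectors $\xi_l$ in general position, and these satisfy a linear relation with all coefficients nonzero. So the function vanishes on tensors carried by generic planes, and these span $\K$.

It follows that $\bar\tau$ is injective. Suppose that $\bar\tau(\Psi)=0$ for an $(n+q)$-form $\Psi$. We integrate by parts to remove the derivatives from $h_1$, take waves for $h_2,\dots,h_q$, and take the Taylor coefficient of $n$ further waves in $u$ at $u_*$. This gives
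\[
\Psi_{R_*}(R_1,\dots,R_{n+q})\det(p_{q+1},\dots,p_{q+n})=0\quad\text{whenever }\textstyle\sum_lp_l=0,
\]
and $\Psi=0$ by \eqref{eq:test}.

A smooth form on $\K$ is called \emph{basic} if it is $G$-invariant and is annihilated by contraction with the vectors tangent to the orbits. For a basic $(n+1)$-form $\alpha$, we define a natural tensor $T_\alpha$ by
\[
\int T_\alpha^{ab}h_{ab}\vol_g=\int\alpha_R(D_hR,\nabla_1R,\dots,\nabla_nR)\vol_g .
\]
Here the components are taken in an oriented orthonormal frame. The variation $D_hR$ depends on how the frame is varied, but only up to a vector tangent to the orbit of $R$, so the integrand is well defined.

\begin{theorem}\label{th:basic}
The tensor $T_\alpha$ is divergence-free, of order at most five and of weight at most $n+2$. The leading part of its Helmholtz operator in weight $n+2$ is the operator of the two-form $\bar\tau(d\alpha)$. In particular, $T_\alpha$ is not variational if $d\alpha\ne0$.
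\end{theorem}

\begin{proof}
For $h=L_\xi g$, the vector $D_hR$ equals $\nabla_\xi R$ up to a vector tangent to the orbit, so the integrand vanishes. The bounds on the order and the weight hold because $D_hR$ has order two in $h$. The one-form of $\bar T_\alpha$ is $\bar\tau(\alpha)$, so the remaining assertions follow from Theorem~\ref{th:lead}(4), from \eqref{eq:stokes}, and from the injectivity of $\bar\tau$.
\end{proof}

\section{Tensors of small weight}

The examples of Theorem~\ref{th:basic} have weight $n+2$. The injectivity of grafting shows that nothing happens below that weight.

\begin{theorem}\label{th:small}
A divergence-free tensor of weight at most $n+1$ is variational. More generally, a divergence-free tensor is variational whenever its Helmholtz operator has weight at most $n+1$.
\end{theorem}

\begin{proof}
Suppose that $H\ne0$, and let $\nu\le n+1$ be the least integer such that $H$ has weight at most $\nu$. Then the leading part $\bar H$ in weight $\nu$ is nonzero. By Corollary~\ref{cor:comp}, it has a nonzero wave component that satisfies \eqref{eq:B} for some admissible planes. This contradicts Theorem~\ref{th:graft}(1).
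\end{proof}

\section{Tensors of the critical weight}

We now prove that in weight $n+2$ there are no counterexamples besides those of Theorem~\ref{th:basic}.

\begin{theorem}\label{th:critical}
Every divergence-free tensor of weight at most $n+2$ is the sum of a variational tensor and a tensor $T_\alpha$. The assignment $T\mapsto d\alpha$ is well defined and induces an isomorphism
\[
\frac{\{\text{divergence-free tensors of weight}\le n+2\}}{\{\text{variational ones among them}\}}\ \cong\ \{\text{closed basic $(n+2)$-forms on }\K\}.
\]
For $n\ge4$, this space is infinite-dimensional.
\end{theorem}

\begin{proof}
Let $\bar H$ be the leading part in weight $n+2$ of the Helmholtz operator of $T$. We first extract a form $\Omega$ from $\bar H$, then show that it determines $\bar H$, and finally check that it is closed and basic.

Fix $R_*$. By Theorem~\ref{th:graft}, the components with $m\le n$ vanish, and for $m=n+1$ we have
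\[
B_j=(-1)^{j-1}\det(p_1,\dots,\widehat{p_j},\dots,p_{n+1})\,\omega(P).
\]
Here $\omega$ depends on the admissible planes $\Pi_l$, and it is linear in each of the tensors $R_l$ carried by them. Being the unique solution of a linear system with regular coefficients, it is a regular vector-valued section of the line bundle $\mathcal O(2,\dots,2)$ over the admissible locus in $\mathrm{Gr}(2,V_\C^*)^{n+1}$.

The complement of that locus has codimension at least two. Indeed, if the planes are not admissible, then some $\det(p_L)$ vanishes identically on $E$, and so $\det(\xi_L)=\det(\zeta_L)=0$ for any bases $\xi_l,\zeta_l$ of the planes. Hence $\omega$ extends to a global section. Sections of $\mathcal O(2)$ on the Grassmannian are linear functions of $(\xi\wedge\zeta)^2$, so $\omega$ is a multilinear function of $R_1,\dots,R_{n+1}\in\K$. It is alternating, because permuting the waves permutes the $B_j$.

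Moreover, the identity $\omega(q)(q,-)=0$ says that the biquadratic expression $\omega(q)(e,e)$ does not change when a multiple of $q$ is added to $e$, so it is a linear function of $(q\wedge e)^2$. Let $R_0$ be the tensor of the wave $e_0^2\exp\langle p_0,x\rangle$ with $p_0=-P$. We have shown that
\begin{equation}\label{eq:Omega}
B_1(e_0,e_0)=\Omega_{R_*}(R_1,R_0,R_2,\dots,R_{n+1})\det(p_2,\dots,p_{n+1})
\end{equation}
for a multilinear function $\Omega_{R_*}$, which is unique by \eqref{eq:test}. Since $\bar H$ is skew-adjoint, the left hand side changes sign when the waves $0$ and $1$ are exchanged. By \eqref{eq:test} again, $\Omega_{R_*}$ is alternating in all its arguments. By uniqueness, it is real and depends linearly on the Taylor coefficients of $\bar H$ at $(R_*,0,0,\dots)$. We have thus obtained a smooth $G$-invariant $(n+2)$-form $\Omega$ on~$\K$.

Let $\bar H'$ be the difference between $\bar H$ and the operator of the two-form $\bar\tau(\Omega)$. The latter operator is skew-adjoint and homogeneous of weight $n+2$, and it annihilates $L_\xi\eta$ and $\partial_au$. These are the only properties used in Corollary~\ref{cor:comp}, which therefore applies to $\bar H'$. By \eqref{eq:Omega}, the components of $\bar H'$ with $m\le n+1$ vanish for all $R_*$.

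Let $m\ge n+2$, and assume that the $(m-1)$-wave component of $\bar H'$ vanishes for all $R_*$. We write the $m$-wave component $(B'_j)$ in terms of maps $\omega_J$ as in Theorem~\ref{th:graft}(2). For $s\ne j$, the restriction of $B'_j$ to $p_s=0$ is the derivative of the $(m-1)$-wave component with respect to $R_*$ in the direction $R_s$, so it is zero. The uniqueness in Theorem~\ref{th:graft}(2), applied to the planes other than $\Pi_s$, shows that $\omega_J=0$ whenever $s\notin J$. Every $J$ misses some $s$, so the $m$-wave component vanishes. By induction, $\bar H'=0$.

The two-form of $\bar H$ is thus $\bar\tau(\Omega)$. It is closed, so $\bar\tau(d\Omega)=0$ and $d\Omega=0$. Let $\xi$ be a linear Killing field, and let $X$ be the corresponding vector field on $\K$, so that
\[
\rho(L_\xi u)=\xi^a\partial_a\rho(u)+X(\rho(u)).
\]
The first summand does not contribute to $\bar\tau(\Omega)$, as $\Omega$ is alternating. Hence Theorem~\ref{th:lead}(3) says that $\bar\tau(\iota_X\Omega)=0$, and $\Omega$ is basic.

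The radial homotopy of the Poincar\'e lemma preserves basic forms, so every closed basic $(n+2)$-form is $d\alpha$ for a basic $\alpha$. By Theorem~\ref{th:basic}, the linear map $T\mapsto\Omega$ sends $T_\alpha$ to $d\alpha$, so it is surjective. Its kernel consists of the tensors whose Helmholtz operator has weight at most $n+1$, and by Theorem~\ref{th:small} these are exactly the variational ones. This proves the first two assertions. For $n\ge4$, we may take $\Omega=\chi(f_1)\,df_1\wedge\dots\wedge df_{n+2}$, where the $f_i$ are independent invariants and $\chi$ is any polynomial.
\end{proof}

\section{Applications and further results}

\subsection{Polynomial tensors}

Our results explain why counterexamples do not show up in calculations with few derivatives. A monomial of degree $m$ and weight $\nu$ in $y_0,y_1,\dots$ contains $w=2m+\nu$ derivatives of the metric in total. Rescaling the metric shows that the parts of a polynomial divergence-free tensor with different $w$ are separately divergence-free.

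\begin{theorem}\label{th:poly}
A polynomial divergence-free tensor with fewer than $3n+4$ derivatives of the metric in each term is variational.
\end{theorem}

\begin{proof}
We may assume that all terms have the same number $w$ of derivatives. Suppose that $H\ne0$, and let $\nu$ be its exact weight. The leading part $\bar H$ is a nonzero polynomial one-form, so it has a nonzero $m$-wave component at $R_*=0$, and $w=2m+\nu$. Theorem~\ref{th:graft}(1) gives $m\ge n+1$ and $\nu\ge n+2$.
\end{proof}

\begin{corollary}
Consider a symmetric $2$-tensor given by a fixed linear combination of contractions of the metric, the curvature and its covariant derivatives. If it is divergence-free in every dimension, then in every dimension it is the Euler--Lagrange tensor of a polynomial curvature invariant.
\end{corollary}

\begin{proof}
Again we may fix $w$. Given $n$, choose $N>\max(n,w)$. In dimension $N$, the form $\theta$ is closed by Theorem~\ref{th:poly}. It is homogeneous of degree $(N-w)/2$ under rescaling of the metric, so Cartan's formula shows that it is the variation of $\frac{2}{N-w}\int\tr T\vol_g$. It remains to restrict this identity to products of $n$-dimensional metrics with a flat torus.
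\end{proof}

\subsection{Tensors of order four}\label{sec:four}

We now return to tensors with arbitrary smooth dependence on the jet of the metric. In low order, the weight is bounded automatically. For order three this is the standard polynomiality argument, see \cite{AP12}.

\begin{theorem}\label{th:bound}
A divergence-free tensor of order at most three has weight at most $n-1$. A divergence-free tensor of order at most four has weight at most $N=\binom n2+1$.
\end{theorem}

\begin{proof}
Write $T=F(y_0,y_1,y_2)$, and put $(\mathcal D_kF)^b=\frac{\partial F^{ab}}{\partial y_k}\cdot(y_{k+1})_a$. By \eqref{eq:nabla}, the divergence of $T$ is $\mathcal D_2F+\mathcal D_1F+\mathcal D'F$. Here $\mathcal D'$ is the sum of $\mathcal D_0$, of terms $\partial/\partial y_1$ with coefficients of weight zero, and of terms $\partial/\partial y_2$ with coefficients of weight at most one. Only $\mathcal D_2F$ involves $y_3$, so
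\begin{equation}\label{eq:div}
\mathcal D_2F=0,\qquad \mathcal D_1F+\mathcal D'F=0 .
\end{equation}
For generic waves with data $p_l$, $R_l$, let $X_l$ and $Y_l$ be the derivatives along $p_l\otimes R_l\in\K_1$ and $p_l^2\otimes R_l\in\K_2$. Putting $y_3=p_l^3\otimes R_l$ in the first equation gives
\begin{equation}\label{eq:Y}
(Y_lF)(p_l,-)=0 .
\end{equation}
Hence all derivatives of $F$ of order $n$ in $y_2$ vanish. If $T$ has order at most three, the same argument applies to $\mathcal D_1F=0$ and to $y_1$, which proves the first assertion.

For the second one, we show by descending induction on $d$ that all derivatives of $F$ of order $m$ in $y_1$ and order $d$ in $y_2$ vanish identically when $m+2d>N$. We know this for $d\ge n$. Let $d<n$, and consider such a derivative $t=X_MY_LF$, where $M$ and $L$ are disjoint sets of $m$ and $d$ waves.

For $s\in M$, we apply $X_{M\setminus s}Y_{L\cup s}$ to the second equation of \eqref{eq:div}. Each resulting term in which $F$ is differentiated more than $d$ times in $y_2$ contains a derivative of weighted order at least $m+2d$, and vanishes by induction. What remains is
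\[
\sum_{l\in L\cup s}\bigl(X_{M\setminus s}X_lY_{(L\cup s)\setminus l}F\bigr)(p_l,-)=0 .
\]
If $d=0$, this reads $t(p_s,-)=0$ for all $s\in M$, and $t=0$ because $m\ge n$.

If $d\ge1$, we contract the equation with $p_s$. The terms with $l\ne s$ contain $Y_s$, so they vanish by \eqref{eq:Y} and the symmetry of $F$. Thus $t(p_s,p_s)=0$ for all $s\in M$. By \eqref{eq:Y}, $t$ is a quadratic form on the $(n-d)$-dimensional quotient of $V^*$ by the $p_l$, $l\in L$. The quantity $2d+\binom{n-d+1}{2}-1$ does not increase for $1\le d\le n-1$, and it equals $N$ for $d=1$. So $m\ge\binom{n-d+1}{2}$, and a quadratic form that vanishes at this many generic points is zero.
\end{proof}

Together with Theorem~\ref{th:small}, the first assertion gives the theorem of Anderson and Pohjanpelto \cite{AP12}. The second one allows us to go one order further in low dimensions.

\begin{theorem}\label{th:four}
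For $n\le4$, every divergence-free tensor of order at most four is variational. For $n=4$, the least order of a divergence-free tensor that is not variational is five.
\end{theorem}

\begin{proof}
For $n\le3$ we have $N\le n+1$, and Theorem~\ref{th:small} applies. For $n=4$ we have $N=7$. The element $-1\in G$ acts on $y_k$ by $(-1)^k$ and acts trivially on $2$-tensors, so only even weights occur, and $T$ has weight at most $6=n+2$. By Theorem~\ref{th:critical}, it is enough to prove that the $6$-form $\Omega$ of $T$ vanishes.

Fix $R_*$, and take six waves $e_l^2\exp\langle p_l,x\rangle$, $0\le l\le5$, with $\sum_lp_l=0$. Let $A_i$ be the Taylor coefficient of $\bar T$ that is multilinear in the five waves other than the $i$-th, evaluated on $(e_i,e_i)$. It is a polynomial in the $p_l$, $l\ne i$, of degree at most four in each of them. By Theorem~\ref{th:lead}(4) and \eqref{eq:Omega},
\[
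A_0-A_1=\Omega_{R_*}(R_1,R_0,R_2,R_3,R_4,R_5)\det(p_2,p_3,p_4,p_5).
\]
We now replace $p_0,p_1,p_2,p_3$ by $p_0-t\xi$, $p_1-s\zeta$, $p_2+t\xi$, $p_3+s\zeta$. Then $A_0$ has degree at most four in $t$, and $A_1$ has degree at most four in $s$. The coefficient of $t^5s^5$ therefore gives
\[
\Omega_{R_*}\bigl((\zeta\wedge e_1)^2,(\xi\wedge e_0)^2,(\xi\wedge e_2)^2,(\zeta\wedge e_3)^2,R_4,R_5\bigr)\det(\xi,\zeta,p_4,p_5)=0 .
\]
Let us call two tensors \emph{incident} if they are carried by planes with a common line. We have shown that $\Omega_{R_*}$ vanishes whenever its arguments include two disjoint incident pairs.

For $n=4$, an alternating form on $\K$ of degree at least four that vanishes whenever two of its arguments are incident is zero. Indeed, let all arguments but the first be carried by generic planes. Let the first argument be $(\xi\wedge e)^2$, where $\xi$ is generic and $e$ ranges over a generic plane. The result is a binary quadratic form in $e$. For each of the other planes $\Pi_l$, it vanishes at the solution of the linear equation $\xi\wedge e\wedge\Lambda^2\Pi_l=0$. It thus has at least three distinct roots, and is zero.

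We apply this remark first to the $4$-form obtained by contracting $\Omega_{R_*}$ with one incident pair, and then to $\Omega_{R_*}$ itself. This gives $\Omega=0$. The last assertion of the theorem now follows from Theorem~\ref{th:gram}(2).
\end{proof}

For $n\ge5$, the answer to Takens' problem is positive in order three and negative in order five, and we do not know what happens in order four. By Theorems~\ref{th:small} and~\ref{th:bound}, a counterexample of order four would have weight between $n+2$ and $\binom n2+1$.

\end{document}
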